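\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Finite subgroups of Cremona groups]{Finite subgroups of the Cremona group with the maximal number of simple factors}
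\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to conjugacy, in every dimension $n$, the finite subgroups of the Cremona group of rank $n$ which involve a product of $n$ non-abelian simple groups or, more generally, the group $A_4^n$. All of them act biregularly on $(\bbP^1)^n$, and every rationally connected $n$-fold with such a group of symmetries is rational. In particular, $A_5\wr S_n$ is a maximal finite subgroup of the Cremona group, and it is unique up to conjugacy.
\end{abstract}

\maketitle

CONTENTS
\begin{itemize}
\item[1.] Introduction
\item[2.] First examples
\item[3.] Rationally connected $G$-varieties
\item[4.] Euler characteristics modulo 2
\item[5.] Rigidity of the product of lines
\item[6.] Birational classes of $T^n$-varieties
\item[7.] The classification
\item[8.] What is left?
\end{itemize}

\section{Introduction}

Let $\Cr(n)$ denote the group of birational transformations of the complex projective space $\bbP^n$. The conjugacy classes of its finite subgroups were found by F. Klein for $n=1$. The case $n=2$ is the subject of the work of I. Dolgachev and V. Iskovskikh \cite{DI}, which rests on an explicit knowledge of Del Pezzo surfaces and conic bundles. For $n=3$ some classes of groups can still be treated by means of the geometry of Fano threefolds. Thus Yu. Prokhorov found the simple groups \cite{Pr1}, and K. Loginov has recently finished the list of abelian groups \cite{Lo2}.

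In higher dimension there is no list of Fano varieties, and most of the general results are bounds. By the work of Prokhorov, C. Shramov \cite{PS} and C. Birkar \cite{Bi}, every finite subgroup of $\Cr(n)$ has a normal abelian subgroup whose index is bounded in terms of $n$. The best bound, called the Jordan constant, is $60$ for $n=1$ and $7200$ for $n=2$ \cite{Ya}. Both values are attained by the group $A_5\wr S_n$ of order $60^nn!$ acting on $(\bbP^1)^n$. J. Koll\'ar and Z. Zhuang \cite{KZ}, following O. Haution \cite{Ha} and J. Xu \cite{Xu}, proved that an abelian $p$-group acting faithfully on a rationally connected $n$-fold has rank at most $pn/(p-1)$. For $p=2$ this implies that a product of non-abelian simple groups acting on such a variety has at most $n$ factors.

In this paper we solve the conjugacy problem for all finite groups for which the last bound is attained. We say that $G$ \emph{involves} a group $H$ if $H$ is isomorphic to a quotient of a subgroup of $G$.

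\begin{theorem}\label{main1}
Let $X$ be a rationally connected variety of dimension $n$, and let $G\subset \Bir(X)$ be a finite group which involves a product of $n$ non-abelian simple groups. Then $X$ is rational, and $G$ is birationally conjugate to the group $A_5\wr W$ acting on $(\bbP^1)^n$, for some subgroup $W\subset S_n$.

The conjugacy classes of such subgroups of $\Cr(n)$ correspond bijectively to the conjugacy classes of subgroups of $S_n$. In particular, $\Cr(n)$ has exactly one conjugacy class of subgroups isomorphic to $A_5\wr S_n$, and these are maximal finite subgroups.
\end{theorem}

This is a consequence of a statement about a solvable group.

\begin{theorem}\label{main2}
Let $X$ be a rationally connected variety of dimension $n$, and let $G\subset \Bir(X)$ be a finite group which involves $A_4^n$. Then there is a birational map $\phi:X\dashrightarrow (\bbP^1)^n$ such that $\phi G\phi^{-1}$ consists of automorphisms. It is unique up to an automorphism of $(\bbP^1)^n$, and it can be chosen so that
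$$A_5^a\times A_4^b\ \subset\ \phi G\phi^{-1}\ \subset\ (A_5\wr S_a)\times (S_4\wr S_b),\qquad a+b=n.$$
\end{theorem}

For $n=2$ both theorems can be read off from \cite{DI}. The closest results known to us in higher dimension concern abelian groups. Loginov \cite{Lo1}, \cite{Lo2} showed that four Fermat threefolds are birationally determined by their diagonal symmetries. J. Moraga \cite{Mo} showed that a Fano type $n$-fold with an action of $(\bbZ/m)^n$ is birationally toric when $m$ is sufficiently large.

The proof uses neither a classification of Fano varieties nor their boundedness. We first look at the normal subgroup $V\cong(\bbZ/2)^{2n}$ of $A_4^n$, for which the inequality of Koll\'ar and Zhuang is an equality. Euler characteristics modulo 2 single out a finite set of divisors, each fixed pointwise by an involution of $V$. We show that
\begin{itemize}
\item these divisors are present on every terminal model, and their involutions generate $V$;
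\item there are at most $3n$ of them, and if there are exactly $3n$, then every equivariant Mori fibration is a conic bundle.
\end{itemize}
The elements of order 3 force the number to be $3n$. This allows an induction on the dimension. To pass from $A_4^n$ to an arbitrary group $G$ we use the Noether--Fano method, in the form developed for direct products by A. Pukhlikov \cite{Pu}.

We do not determine the Jordan constant of $\Cr(n)$. Theorem \ref{main2} gives the sharp bound $|G|\le 60^nn!$ only for the groups to which it applies (see Section \ref{left}).

\section{First examples}

\subsection{The product of lines}
We fix tetrahedral, octahedral and icosahedral subgroups $T\cong A_4$, $O\cong S_4$, $I\cong A_5$ of $\PGL(2)$ with $T\subset O\cap I$. The following facts are classical.
\begin{itemize}
\item Every orbit of $T$ on $\bbP^1$ has at least 4 points.
\item Any two faithful actions of $A_4$ on $\bbP^1$ are isomorphic, by a unique isomorphism.
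\item The finite subgroups containing $T$ are $T$, $O$, $I$ and one more group $I'$, which is conjugate to $I$ under $O$. The normalizers of $T$, $O$, $I$ are $O$, $O$, $I$, respectively.
\end{itemize}
Put $Z_n=(\bbP^1)^n$, so that $\Aut(Z_n)=\PGL(2)\wr S_n$. The factorwise action of $T^n$ on $Z_n$ will be called \emph{standard}. We write $V_i$ for the Klein four-group in the $i$th factor of $T^n$. For $J\subset\{1,\ldots,n\}$ we denote by $T^J$ and $V_J$ the products of the corresponding factors.

\begin{lemma}\label{over}
The centralizer of $T^n$ in $\Aut(Z_n)$ is trivial. A finite subgroup $\Gamma\subset \Aut(Z_n)$ containing $T^n$ is conjugate under $O\wr S_n$ to a group lying between $I^a\times T^b$ and $(I\wr S_a)\times(O\wr S_b)$, where $a+b=n$. There are finitely many such $\Gamma$, and each has a finite normalizer.
\end{lemma}

\begin{proof}
An automorphism commuting with $T^n$ cannot permute the factors, so it is trivial. Let $P_i$ be the $i$th projection of $\Gamma\cap \PGL(2)^n$. After a conjugation, $P_i=I$ for $i\le a$, and $P_i=T$ or $O$ for $i>a$. The group $\Gamma$ normalizes $\prod P_i$, which gives the upper bound. The intersection of $\Gamma$ with the $i$th factor is normal in $P_i$ and contains $T$, which gives the lower bound. The normalizer of $\Gamma$ embeds in $\Aut(\Gamma)$.
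\end{proof}

\subsection{Smaller groups}
The theorems fail with $n-1$ factors in place of $n$. The groups $A_5^{n-1}\times \bbZ/m$ act on $Z_n$ for every $m$, and $A_5^{n-2}\times A_6$ acts on $Z_{n-2}\times\bbP^2$. Nor can $A_4^n$ be replaced by its subgroup $(\bbZ/2)^{2n}$. This group acts by changes of signs on any smooth intersection of $n$ diagonal quadrics in $\bbP^{2n}$. Already for $n=2$ one gets in this way a two-parameter family of conjugacy classes \cite{DI}.

\section{Rationally connected $G$-varieties}

We work over $\bbC$. Everything is valid over any algebraically closed field of characteristic zero, and we will apply our results to geometric generic fibres.

Let $G$ be a finite group. A \emph{$G$-variety} is a normal projective variety with a faithful action of $G$. Every finite subgroup of $\Bir(X)$ acts biregularly on some smooth projective model of $X$. A \emph{$G$-prime divisor} is the reduced sum of the $G$-orbit of a prime divisor. A \emph{$G$-Mori fibration} is an equivariant contraction $\pi:X\to B$ with $\dim B<\dim X$ such that $X$ is terminal, invariant Weil divisors on $X$ are $\bbQ$-Cartier, $-K_X$ is $\pi$-ample, and the invariant relative Picard number is 1. A birational map is a \emph{birational contraction} if its inverse contracts no divisor. A normal projective variety $X$ is of \emph{Fano type} if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef and big.

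Besides the negativity lemma and the vanishing theorems of Kawamata--Viehweg and Nadel (see \cite{KM}, \cite{La}), we use the following results.

\begin{itemize}
\item[(A)] One can run a terminating $G$-equivariant minimal model program, starting from a terminal $G$-variety whose invariant divisors are $\bbQ$-Cartier, over any base $B$ in each of the following two cases. If the map to $B$ is birational, the program ends with a terminal variety whose canonical class is nef over $B$. If the general fibre is uniruled, it ends with a $G$-Mori fibration over $B$. See \cite{BCHM} and \cite{Pr2}.

\item[(B)] Varieties of Fano type are rationally connected \cite{Zh}. The property of being of Fano type is preserved by the steps of the minimal model program, and it passes to the base of a contraction \cite[Lemma 2.8]{PSh}.

\item[(C)] Let $(Y,\Delta)$ be a projective log canonical pair with $-(K_Y+\Delta)$ nef. Suppose that $\sum a_jD_j\le\Delta$, where $a_j\ge0$ and the $D_j$ are nonzero effective Weil divisors which are $\bbQ$-Cartier and numerically proportional. Then $\sum a_j\le \dim Y+1$. This is a special case of \cite[Corollary 1.3]{BMSZ}.

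\item[(D)] A non-abelian finite simple group contains $(\bbZ/2)^2$, by the theorems of Feit--Thompson, Burnside and Brauer--Suzuki. If it does not contain $(\bbZ/2)^3$, it is $L_2(q)$, $L_3(q)$ or $U_3(q)$ with $q$ odd, or one of $U_3(4)$, $A_7$, $M_{11}$ \cite{ABG}. Each of these groups contains $A_4$.
\end{itemize}

Fact (D) is needed only to deduce Theorem \ref{main1} from Theorem \ref{main2}. Note also that if we apply (A) to a resolution of a terminal variety $X$, over $X$, then the resulting morphism to $X$ contracts no divisor. This follows from the negativity lemma.

\section{Euler characteristics modulo 2}

\subsection{The basic estimate}
Let $V\cong(\bbZ/2)^r$. Its representation ring modulo 2 is
$$R=\bbF_2[u_1,\ldots,u_r]/(u_1^2,\ldots,u_r^2),\qquad u_i=1+\chi_i,$$
where $\chi_1,\ldots,\chi_r$ is a basis of the group of characters. Let $\frakm=(u_1,\ldots,u_r)$. Then $\frakm^r\ne0$, and the annihilator of $\frakm^{j}$ is $\frakm^{r+1-j}$ for $0\le j\le r+1$. The map $\chi\mapsto1+\chi$ is an isomorphism from the group of characters onto $\frakm/\frakm^2$.

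By a \emph{$V$-sheaf} on a projective scheme with an action of $V$ we mean an equivariant coherent sheaf $\calF$. We put
$$e(\calF)=\sum_i(-1)^i[H^i(\calF)]\in R.$$
This function is additive in exact sequences and compatible with derived direct images.

We will use d\'evissage in the following form (compare \cite{ELW}, \cite{Ha}). Consider the Grothendieck group of $V$-sheaves on $Y$ with support of dimension at most $d$. It is generated by the classes $[R\sigma_*\calF']$, where $\sigma:Y'\to Y$ is an equivariant resolution of the orbit of an irreducible subvariety of dimension at most $d$, and $\calF'$ is a $V$-sheaf on $Y'$. Indeed, modulo sheaves with support of smaller dimension, any class is a sum of classes of sheaves $\calF$ on such reduced orbits, and $\calF$ agrees with $R\sigma_*\sigma^*\calF$ on a dense open subset of the orbit.

\begin{lemma}\label{weight}
Let $V$ act on a smooth projective scheme $Y$ of dimension $d$, permuting its components transitively. Let $k$ be the rank of the kernel $K$ of the action. Then $\frakm^{2d+k+1}e(\calF)=0$ for every $V$-sheaf $\calF$ on $Y$.
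\end{lemma}

\begin{proof}
We use induction on $d$. Let $\mathfrak{a}\subset R$ be the ideal generated by the elements $1+\chi$ with $\chi$ trivial on $K$. In a suitable basis $\mathfrak a=(u_{k+1},\ldots,u_r)$. Every nonzero monomial of degree greater than $k$ contains one of these variables, so
$$\frakm^{2d+k+1}=\frakm^{2d+k}\mathfrak a.$$

Let $\chi$ be trivial on $K$. Since $V/K$ acts freely on a dense open subset of $Y$, there is a semi-invariant rational function with character $\chi$ which is invertible on an invariant dense open subset. Over this subset it gives an isomorphism between $\calF$ and $\chi\otimes\calF$. Hence $[\calF]-[\chi\otimes\calF]$ is a combination of classes of sheaves with support of dimension less than $d$. In particular, it is zero if $d=0$.

By d\'evissage, $(1+\chi)e(\calF)$ is a sum of terms $e(\calF')$, where $\calF'$ lives on a resolution $Y'$ of an orbit of subvarieties of dimension $d'<d$. Let $K'$ be the kernel of the action on $Y'$, and let $k'$ be its rank. The group $K'/K$ acts faithfully on the normal space at a general point of the image of $Y'$. Therefore $k'\le k+d-d'$, and
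$$2d'+k'+1\le d+d'+k+1\le 2d+k.$$
By induction $\frakm^{2d+k}e(\calF')=0$. Thus $\frakm^{2d+k}\mathfrak a$ annihilates $e(\calF)$.
\end{proof}

Let $X$ be a smooth rationally connected $V$-variety of dimension $n$. Then $e(\calO_X)=1$, so the lemma gives $\frakm^{2n+1}=0$, that is,
\begin{equation}\label{rank}
r\le 2n.
\end{equation}
This is the inequality of Koll\'ar and Zhuang \cite[Corollary 11]{KZ} for $p=2$. By resolution it holds for singular varieties as well.

\subsection{Essential divisors}
\emph{In the rest of this section we assume that $r=2n$.} For the moment $X$ is smooth.

A subvariety of codimension $c$ is fixed pointwise by a subgroup of rank at most $c$. Let $\calF$ be a $V$-sheaf on $X$ whose support has codimension at least $c$. By d\'evissage and Lemma \ref{weight}, $\frakm^{2n-c+1}e(\calF)=0$. Hence
\begin{equation}\label{codim}
e(\calF)\in\frakm^c.
\end{equation}

\begin{definition}
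For a $V$-prime divisor $D\subset X$, let $\epsilon(D)$ be the class of $e(\calO_D)$ in $\frakm/\frakm^2$. We call $D$ \emph{essential} if $\epsilon(D)\ne0$.
\end{definition}

For example, the essential divisors of the Klein four-group on $\bbP^1$ are its three orbits of length two.

\begin{lemma}\label{ess}
\begin{itemize}
\item[(i)] If a $V$-sheaf $\calF$ is supported on $D$ and has length $m$ at its generic points, then $e(\calF)\equiv m\epsilon(D) \bmod \frakm^2$.
\item[(ii)] For an invariant divisor $F=\sum m_DD$ we have
$$e(\calO_X(F))\equiv 1+\sum m_D\epsilon(D) \mod \frakm^2.$$
\item[(iii)] All smooth $V$-models of $X$ have the same essential divisors.
\item[(iv)] An essential divisor $D$ is fixed pointwise by a unique involution $\tau_D\in V$. These involutions generate $V$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Over a dense invariant open subset of $D$, the sheaf $\calF$ has a filtration with $m$ quotients of the form $\chi\otimes\calO_D$. To see this, filter by powers of the ideal of $D$, decompose with respect to the characters of the kernel of the action on $D$, extend these characters to $V$, and apply Hilbert's Theorem 90. By \eqref{codim}, sheaves supported on the complement of this open subset do not contribute modulo $\frakm^2$. Finally, $(1+\chi)e(\calO_D)\in\frakm^2$.

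(ii) Add or subtract one $V$-prime divisor at a time, and apply (i).

(iii) It suffices to consider an equivariant birational morphism $\sigma:X'\to X$ of smooth models. Let $D'\subset X'$ be a $V$-prime divisor. We have $e(\calO_{D'})=e(R\sigma_*\calO_{D'})$. If $D'$ is exceptional, then $\epsilon(D')=0$ by \eqref{codim}. Otherwise $\epsilon(D')=\epsilon(\sigma(D'))$ by (i).

(iv) The kernel of the action on $D$ has order at most 2. If it is trivial, then Lemma \ref{weight}, applied to a resolution $\widetilde D$ of $D$, gives $\frakm^{2n-1}e(\calO_{\widetilde D})=0$. Then $e(\calO_{\widetilde D})\in\frakm^2$, and $\epsilon(D)=0$ by (i).

Suppose that a character $\chi$ is trivial on all the $\tau_D$. Let $h$ be a nonzero semi-invariant rational function with this character. Since $\calO_X(\operatorname{div}h)\cong\chi\otimes\calO_X$, part (ii) gives
$$1+\chi\equiv\sum \ord_D(h)\,\epsilon(D)\mod\frakm^2.$$
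For essential $D$, the involution $\tau_D$ preserves $h$ and acts by $-1$ in the normal direction to $D$. So $\ord_D(h)$ is even. Hence $1+\chi\in\frakm^2$, and $\chi$ is trivial.
\end{proof}

Thus the essential divisors, regarded as orbits of valuations, form a finite set which depends only on the action of $V$ on the field $\bbC(X)$. We denote their number by $s(X)$, also when $X$ is singular.

\begin{proposition}\label{survive}
Every essential divisor appears as a divisor on every terminal $V$-model of $X$.
\end{proposition}

\begin{proof}
Resolve the terminal model and run the minimal model program over it. In view of the remark at the end of Section 3, it is enough to show that no step contracts an essential divisor. Flips contract no divisors. Let $\pi:X_1\to X_2$ be a divisorial step, with $V$-prime exceptional divisor $E$. By induction we may assume that all essential divisors appear on $X_1$. We have
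$$K_{X_1}=\pi^*K_{X_2}+aE,\qquad a>0,$$
and $-E$ is $\pi$-ample.

Let $\sigma:X'\to X_1$ be an equivariant log resolution of $(X_1,E)$. For a rational number $t\in[0,a]$ consider the invariant divisor
$$F_t=\lceil K_{X'}-\sigma^*K_{X_1}+t\sigma^*E\rceil .$$
It is effective, because $X_1$ is terminal, and it is exceptional over $X_2$. So the direct image of $\calO_{X'}(F_t)$ on $X_2$ is $\calO_{X_2}$. The divisor $\sigma^*(tE-K_{X_1})$ is numerically equivalent over $X_2$ to $(t-a)\sigma^*E$, which is nef over $X_2$. By the relative Kawamata--Viehweg theorem, the higher direct images of $\calO_{X'}(F_t)$ vanish. Since $X_2$ has rational singularities, we get
$$e(\calO_{X'}(F_t))=e(\calO_{X_2})=1.$$

For small $t>0$, the difference $F_t-F_0$ is the proper transform of $E$ plus a sum of $\sigma$-exceptional divisors. The latter are not essential. Comparing $F_t$ and $F_0$ by Lemma \ref{ess}(ii), we obtain $\epsilon(E)=0$.
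\end{proof}

\subsection{The number of essential divisors}
Let $X\to B$ be an equivariant contraction whose general fibre $F$ is rationally connected of dimension $f$. Let $V_F$ be the kernel of the action on $B$, and let $V_B=V/V_F$. These groups act faithfully on $F$ and $B$, respectively. Applying \eqref{rank} to both actions, we find
\begin{equation}\label{ranks}
\operatorname{rank}V_F=2f,\qquad \operatorname{rank}V_B=2(n-f).
\end{equation}
In particular, $s(B)$ is defined. It is zero if $B$ is a point.

\begin{proposition}\label{count}
We have $s(X)\le3n$. Suppose that $s(X)=3n$, and that $X\to B$ is a $V$-Mori fibration. Then its general fibre is a curve, and exactly three essential divisors dominate $B$.
\end{proposition}

\begin{proof}
We use induction on $n$, and may assume that $\pi:X\to B$ is a $V$-Mori fibration. By Proposition \ref{survive}, all essential divisors lie on $X$.

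Let $D_1,\ldots,D_h$ be those which dominate $B$. Their involutions belong to $V_F$. The divisors $D_j|_F$ are $\bbQ$-Cartier, are numerically proportional to $-K_F$, and have no common components. Put $Y=F/V_F$, and let $\Delta$ be the branch divisor of $F\to Y$, taken with coefficient $\frac12$. Then $(Y,\Delta)$ is klt, $-(K_Y+\Delta)$ is ample, and $\Delta\ge\frac12\sum\bar D_j$, where $\bar D_j$ is the image of $D_j|_F$. If $h>0$, we can apply (C) to $\Delta+\delta\bar D_1$ with small $\delta>0$. This gives $h/2<f+1$, so
$$h\le 2f+1.$$

Let $D$ be an essential divisor which does not dominate $B$. It is numerically trivial over $B$, so a multiple of $D$ is the pullback of a divisor on $B$. Thus $D_B=\pi(D)$ is a $V_B$-prime divisor and $D=\pi^{-1}(D_B)$. We claim that $D_B$ is essential. Replace $\pi$ by an equivariant morphism of smooth models, and the two divisors by their proper transforms. Choose a splitting $V=V_F\times V_B$. Each sheaf $R^i\pi_*\calO_D$ is a direct sum of sheaves $\chi\otimes\calF$, where $\chi$ is a character of $V_F$ and $\calF$ is a $V_B$-sheaf supported on $D_B$. If $D_B$ were not essential, Lemma \ref{ess}(i) would give $e(\calF)\in\frakm^2$ for all these sheaves, and so $\epsilon(D)=0$. This proves the claim.

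The map $D\mapsto D_B$ is injective, and therefore
$$s(X)\le h+s(B)\le 2f+1+3(n-f)=3n-(f-1).$$
If $s(X)=3n$, then $f=1$ and $h=3$.
\end{proof}

\section{Rigidity of the product of lines}

In this section $T^n$ acts on $Z_n$ in the standard way. The results are equivariant counterparts of known statements on products (see \cite{Pu}, \cite{CS}). In our situation they have short direct proofs. A linear system is \emph{mobile} if it has no fixed components.

\subsection{Invariant linear systems}

\begin{lemma}\label{can}
Let $B$ be a smooth variety, and let $T$ act on $\bbP^1\times B$ through the first factor. Let $\calH$ be an invariant mobile linear system of degree $d>0$ on the fibres $\bbP^1\times\{b\}$. If no fibre lies in its base locus, then the pair $(\bbP^1\times B,\frac2d\calH)$ is canonical.
\end{lemma}

\begin{proof}
The base divisor of the restriction of $\calH$ to a fibre is $T$-invariant of degree at most $d$. So its multiplicities are at most $d/4$. Hence $\frac2d\calH$ has multiplicity at most $\frac12$ at every point. On a smooth variety, multiplicity at most 1 everywhere implies that the pair is canonical.
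\end{proof}

\begin{lemma}\label{NF}
Let $\calH$ be a $T^n$-invariant mobile linear system on $Z_n$ of multidegree $(d_1,\ldots,d_n)$, with all $d_i>0$. Let $Y\to Z_n$ be a resolution of its base locus, and let $\calH_Y$ be the proper transform. Then $K_Y+t\calH_Y$ is pseudo-effective for $t\ge 2/\min d_i$.
\end{lemma}

\begin{proof}
This is clear for $n=1$. In general we may assume that $d_1$ is the smallest degree and $t=2/d_1$. Write the equations of the members of $\calH$ as binary forms in the first pair of variables. Their coefficients span a $T^{n-1}$-invariant mobile system $\calH'$ on $Z_{n-1}$ of multidegree $(d_2,\ldots,d_n)$. Let $B\to Z_{n-1}$ be a resolution of its base locus.

The proper transform $\widetilde\calH$ of $\calH$ on $\bbP^1\times B$ has no fibre in its base locus, and $K_{\bbP^1\times B}+t\widetilde\calH$ is the pullback of $K_B+t\calH'_B$. The last class is pseudo-effective by induction. By Lemma \ref{can}, the pair $(\bbP^1\times B,t\widetilde\calH)$ is canonical. So the adjoint class stays pseudo-effective on a common resolution of $\bbP^1\times B$ and $Y$, and we can push it down to $Y$.
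\end{proof}

\begin{proposition}\label{rigid}
A birational transformation of $Z_n$ normalizing $T^n$ is biregular. The centralizer of $T^n$ in $\Bir(Z_n)$ is trivial.
\end{proposition}

\begin{proof}
Let $\calH$ be an invariant mobile pencil on $Z_n$ whose general member is irreducible and rationally connected. We claim that it is the pencil of fibres of a projection to $\bbP^1$. This is obvious for $n=1$. If $n\ge2$, a resolution $Y$ of the pencil is covered by curves $C$ with $K_Y\cdot C<0$ and $\calH_Y\cdot C=0$. So $K_Y+t\calH_Y$ is not pseudo-effective for any $t$. By Lemma \ref{NF}, some $d_i$ is zero. Then $\calH$ comes from a pencil on $Z_{n-1}$ with the same properties, and the claim follows by induction.

If $g$ normalizes $T^n$, the claim applies to the transforms under $g$ of the $n$ coordinate pencils. Thus $g$ permutes these pencils, and so it is biregular. The second assertion follows from Lemma \ref{over}.
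\end{proof}

\subsection{Invariant divisors}

\begin{lemma}\label{lct}
Let $D$ be an effective $T^n$-invariant $\bbQ$-divisor on $Z_n$ with $D\sim_\bbQ-K_{Z_n}$. Then $(Z_n,2D)$ is log canonical. Every exceptional divisor over $Z_n$ has non-negative discrepancy with respect to $(Z_n,D)$.
\end{lemma}

\begin{proof}
Suppose that the multiplier ideal $\calJ$ of $\lambda D$ is non-trivial for some rational $\lambda<2$. Let $k=(k_1,\ldots,k_n)\in\{2,3\}^n$. Since $k_i+2-2\lambda>0$, Nadel's theorem gives $H^i(\calJ(k))=0$ for $i>0$. The zero set of $\calJ$ contains an orbit of $T^n$, which is a product of $n$ sets with at least 4 points each. No nonzero form of multidegree $k$ vanishes on such a set, so $H^0(\calJ(k))=0$ too.

By Riemann--Roch, the Euler characteristic of $\calJ(k)$ is a polynomial of degree at most 1 in each $k_i$, in which $k_1\cdots k_n$ has coefficient 1. It cannot vanish on all of $\{2,3\}^n$. This contradiction proves the first assertion.

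Let $E$ be an exceptional divisor, and let $a\ge1$ be its discrepancy over the smooth variety $Z_n$. We have shown that $2\ord_E(D)\le a+1$. Hence $a-\ord_E(D)\ge(a-1)/2\ge0$.
\end{proof}

\section{Birational classes of $T^n$-varieties}

In this section $X$ is a rationally connected $T^n$-variety of dimension $n$, and $V=V_1\times\cdots\times V_n$. The $V_i$ are pairwise non-isomorphic irreducible $T^n$-modules. So the normal subgroups of $T^n$ contained in $V$ are the groups $V_J$. Since $V$ is its own centralizer, every non-trivial normal subgroup of $T^n$ meets $V$ non-trivially.

\subsection{Mori fibrations}

\begin{lemma}\label{three}
The general fibre of any $V$-Mori fibration on a model of $X$ is a curve. The kernel of the action of $V$ on the base is one of the groups $V_j$.
\end{lemma}

\begin{proof}
The group $T^n$ normalizes $V$, so it permutes the essential divisors. Hence the involutions $\tau_D$ form a union of conjugacy classes of $T^n$. The class of an element of $V$ with $k$ non-trivial coordinates has $3^k\ge3k$ elements, with equality only for $k=1$. Since the $\tau_D$ generate $V$, each coordinate is non-trivial on one of these classes. So there are at least $3n$ involutions $\tau_D$.

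By Proposition \ref{count}, we must have $s(X)=3n$. It follows that distinct essential divisors have distinct involutions, and that each involution lies in one of the $V_i$. The same proposition shows that the fibres are curves and that three essential divisors dominate the base. By \eqref{ranks}, their involutions are the three non-trivial elements of the kernel. The product of two of them is the third, so all three lie in the same $V_j$.
\end{proof}

\begin{proposition}\label{conic}
The general fibre of a $T^n$-Mori fibration $\pi:X\to B$ is a curve.
\end{proposition}

\begin{proof}
Take a resolution of $X$ and run the $V$-equivariant minimal model program, first over $X$ and then over $B$. We obtain a birational contraction $X\dashrightarrow X'$ over $B$ and a $V$-Mori fibration $X'\to B'$ over $B$. By Lemma \ref{three}, its general fibre $C$ is a curve, and the kernel of the action of $V$ on $B'$ is some $V_j$. The map $X'\dashrightarrow X$ is an open embedding outside a subset of codimension at least 2, and $C$ avoids this subset. So we may regard $C$ as a curve in a fibre of $\pi$.

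Suppose that the general fibre $F$ of $\pi$ has dimension $f\ge2$. It is a terminal Fano variety, and by \eqref{ranks} it carries a faithful action of a subgroup $V_F\subset V$ of rank $2f$. By Lemma \ref{ess}(iv) and Proposition \ref{survive}, applied to $F$, the group $V_F$ is generated by involutions which fix a divisor of $F$ pointwise. One of them, say $\tau$, does not belong to $V_j$. Since $F$ is general, $\tau$ fixes pointwise a prime divisor of $X$ which dominates $B$.

Let $D$ be the $T^n$-orbit of this divisor. The invariant relative Picard number is 1, so $D$ is $\pi$-ample and $D\cdot C>0$. Therefore some component of $D$ appears on $X'$ and dominates $B'$. This component is fixed pointwise by a conjugate of $\tau$, which must then act trivially on $B'$ and belong to $V_j$. Since $V_j$ is normal in $T^n$, this contradicts the choice of $\tau$.
\end{proof}

\subsection{The birational model}

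\begin{lemma}\label{split}
Let $X\to B$ be an equivariant contraction such that $T^J$ acts trivially on $B$. Suppose that the geometric generic fibre is $T^J$-isomorphic to $Z_f$, where $f=|J|$. Then there is a $T^n$-equivariant birational map $X\dashrightarrow Z_f\times B$ which is an isomorphism over a dense open subset of $B$. Here the factors of $T^n$ outside $J$ act trivially on $Z_f$.
\end{lemma}

\begin{proof}
By Lemma \ref{over}, the equivariant isomorphism of the geometric generic fibre with $Z_f$ is unique. Hence it is Galois invariant, and defines a rational map $X\dashrightarrow Z_f$. The remaining factors of $T^n$ commute with $T^J$, so by uniqueness they preserve this map.
\end{proof}

\begin{theorem}\label{model}
\begin{itemize}
\item[(i)] Let $X\to B$ be an equivariant contraction whose general fibre is rationally connected of dimension $f>0$. Then the kernel of the action of $T^n$ on $B$ is $T^J$ for some $J$ with $|J|=f$.
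\item[(ii)] There is a unique $T^n$-equivariant birational map $X\dashrightarrow Z_n$.
\end{itemize}
\end{theorem}

\begin{proof}
We prove both statements by induction on $n$, the case $n=0$ being trivial.

(i) By \eqref{ranks}, the kernel meets $V$ in a subgroup $V_J$ with $|J|=f$. The product $T^{n-f}$ of the other factors acts faithfully on $B$, because the kernel of its action meets $V$ trivially. By induction, $B$ is equivariantly birational to $Z_{n-f}$. The group $T^J$ commutes with $T^{n-f}$, so it acts trivially on $B$ by Proposition \ref{rigid}.

(ii) We may assume that $X\to B$ is a $T^n$-Mori fibration. By Proposition \ref{conic} and part (i), its geometric generic fibre is $\bbP^1$ with a faithful action of one factor $T$. Lemma \ref{split} gives an equivariant birational map to $\bbP^1\times B$, and we apply the induction hypothesis to $B$. The uniqueness follows from Proposition \ref{rigid}.
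\end{proof}

\subsection{Models of Fano type}
A finite group containing $T^n$ need not normalize it, so Proposition \ref{rigid} does not yet describe such groups. For this we need a biregular statement.

\begin{theorem}\label{fano}
A $T^n$-variety $X$ of Fano type and of dimension $n$ is equivariantly isomorphic to $Z_n$.
\end{theorem}

\begin{proof}
We use induction on $n$. Let $(X,\Delta)$ be klt with $-(K_X+\Delta)$ nef and big. By (A), there is an equivariant birational morphism $X_1\to X$ such that $X_1$ is terminal, its invariant divisors are $\bbQ$-Cartier, and $K_{X_1}$ is nef over $X$. Write the pullback of $K_X+\Delta$ as $K_{X_1}+\Delta_1$. The negativity lemma gives $\Delta_1\ge0$, so $X_1$ is of Fano type.

Run the minimal model program $X_1\dashrightarrow X_2$, ending with a $T^n$-Mori fibration $\pi:X_2\to B$. Its general fibre is a curve, and $B$ is of Fano type by (B). By Theorem \ref{model}(i) and induction, $B\cong Z_{n-1}$. Lemma \ref{split} gives an equivariant birational map
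$$\psi:X_2\dashrightarrow\bbP^1\times B=Z_n$$
over $B$.

Let us show that $\psi$ is a birational contraction. Choose a very ample linear system $\calH_2=|-mK_{X_2}+\pi^*L|$, and let $\calH$ be its proper transform on $Z_n$. It has degree $2m$ on the fibres, and it is invariant under the factor $T$ which acts trivially on $B$. Remove from $B$ the points whose fibres lie in the base locus of $\calH$. They form a subset of codimension at least 2, so no divisor of $Z_n$ is lost. Over the remaining open set, $(Z_n,\frac1m\calH)$ is canonical by Lemma \ref{can}, and $(X_2,\frac1m\calH_2)$ is terminal. Both adjoint classes are numerically trivial over the base. By the negativity lemma, every divisor has the same discrepancy with respect to the two pairs. A divisor on $Z_n$ has discrepancy zero, so it is not exceptional over $X_2$.

It follows that $X_1\dashrightarrow Z_n$ is a birational contraction. Suppose that it contracts a divisor $E$. Since $-K_{X_1}$ is big, there is an effective $\bbQ$-divisor $D_1\sim_\bbQ-K_{X_1}$ containing $E$ in its support. After averaging, it is $T^n$-invariant. Let $D$ be its image on $Z_n$. Both $K_{X_1}+D_1$ and $K_{Z_n}+D$ are $\bbQ$-linearly trivial, so the two pairs have the same discrepancies. Thus $E$ has negative discrepancy with respect to $(Z_n,D)$, contrary to Lemma \ref{lct}.

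Hence $X_1$ and $Z_n$ are isomorphic in codimension 1. Every big divisor on $Z_n$ is ample. Applying this to the transform of an ample divisor on $X_1$, we see that $X_1\dashrightarrow Z_n$ is an isomorphism. Applying it to the pullback of an ample divisor on $X$, we see that $X_1\to X$ is finite, and so is an isomorphism too.
\end{proof}

\section{The classification}

\subsection{Quotients}
First we show that $T^n$ cannot occur as a proper quotient.

\begin{proposition}\label{quot}
Let a finite group $H$ act faithfully on a rationally connected variety $X$ of dimension $n$. If $N\subset H$ is a normal subgroup with $H/N\cong T^n$, then $N$ is trivial.
\end{proposition}

\begin{proof}
We use induction on $n$, and may assume that $X\to B$ is an $H$-Mori fibration. Let $F$ be its general fibre, and let $f=\dim F$. Denote by $N_F$ and $N_B$ the kernel and the image of the action of $N$ on $B$.

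The group $T^n$ acts faithfully on $X/N$, and the general fibre of $X/N\to B/N$ is $Y=F/N_F$. Write $K_F$ as the pullback of $K_Y+\Delta$, where $\Delta$ is the branch divisor with its usual coefficients $1-1/m\ge\frac12$. The pair $(Y,\Delta)$ is klt, and $-(K_Y+\Delta)$ is ample. By Theorem \ref{model}(i), the kernel of the action of $T^n$ on $B/N$ is $T^J$ with $|J|=f$. By Theorem \ref{fano}, $Y$ is $T^J$-isomorphic to $Z_f$.

The divisor $\Delta$ is $T^J$-invariant, since it is the restriction of the branch divisor of $X\to X/N$. If $\Delta\ne0$, its support meets a general line $C$ of one of the rulings of $Z_f$, and hence meets it in at least 4 points. Then
$$(K_Y+\Delta)\cdot C\ge-2+4\cdot\tfrac12=0,$$
a contradiction. So $\Delta=0$. By purity of the branch locus, $F\to Z_f$ is \'etale, and therefore $N_F$ is trivial.

The quotient by $N_B$ of the image of $H$ in $\Aut(B)$ is the group which acts faithfully on $B/N$, namely $T^{n-f}$. By induction $N_B$ is trivial as well.
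\end{proof}

\subsection{Groups containing $T^n$}

\begin{proposition}\label{regular}
Let $X$ be a rationally connected variety of dimension $n$, and let $G\subset\Bir(X)$ be a finite group containing $T^n$. Then the map $X\dashrightarrow Z_n$ of Theorem \ref{model} makes the action of $G$ biregular.
\end{proposition}

\begin{proof}
We use induction on $n$, and may assume that $X\to B$ is a $G$-Mori fibration of relative dimension $f$. By Theorem \ref{model}(i), the kernel of the action of $T^n$ on $B$ is $T^J$ with $|J|=f$. The geometric generic fibre is a terminal Fano variety, so it is $T^J$-isomorphic to $Z_f$ by Theorem \ref{fano}.

Apply Lemma \ref{split}, and apply the induction hypothesis to the image of $G$ in $\Aut(B)$. This identifies $X$ birationally and $T^n$-equivariantly with $Z_f\times Z_{n-f}$ in such a way that each $g\in G$ acts by a formula
$$(z,b)\mapsto(\alpha_g(b)z,\ \beta_gb).$$
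Here $\beta_g\in\Aut(Z_{n-f})$, and $\alpha_g$ is a morphism from a dense open subset of $Z_{n-f}$ to $\Aut(Z_f)$. It remains to show that $\alpha_g$ is constant.

Let $G_F$ be the kernel of $g\mapsto\beta_g$. For general $b$, the elements $\alpha_g(b)$ with $g\in G_F$ form a finite subgroup of $\Aut(Z_f)$ containing $T^J$. By Lemma \ref{over}, there are finitely many such subgroups. So $\alpha_g$ is constant for $g\in G_F$, and we may regard $G_F$ as a subgroup of $\Aut(Z_f)$. For arbitrary $g\in G$, the element $\alpha_g(b)$ normalizes $G_F$. This normalizer is finite by the same lemma, so $\alpha_g$ is again constant.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main2}]
By Proposition \ref{quot}, $G$ contains $T^n$. Proposition \ref{regular} provides the map $\phi$, and Lemma \ref{over} describes the group $\phi G\phi^{-1}$.

Let $\phi'$ be another birational map to $Z_n$ which makes $G$ biregular. It defines a biregular action of $T^n$ on $Z_n$. By Theorem \ref{fano}, this action becomes standard after $\phi'$ is composed with an automorphism. The composition is then the unique map of Theorem \ref{model}(ii).
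\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $H\subset G$ have a quotient $H/N=H_1\times\cdots\times H_n$, where the $H_i$ are non-abelian simple groups. This quotient acts faithfully on the rationally connected variety $X/N$. By \eqref{rank} and (D), no $H_i$ contains $(\bbZ/2)^3$, and each $H_i$ contains a subgroup isomorphic to $T$. Proposition \ref{quot}, applied to the preimage of $T^n$ in $H$, shows that $N$ is trivial.

By Proposition \ref{regular}, we may assume that $X=Z_n$, that $G\subset\Aut(Z_n)$, and that $T^n$ acts in the standard way. The $i$th factor of $T^n$ lies in the kernel of $H_i\to S_n$, so $H_i\subset\PGL(2)^n$ by simplicity. For the same reason, $H_i$ has trivial projections to all factors except the $i$th. Hence $H_i\cong A_5$. By Lemma \ref{over}, after a conjugation we have $I^n\subset G\subset I\wr S_n$, that is, $G=I\wr W$ for some $W\subset S_n$.

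Conjugate subgroups $W$ give conjugate groups $G$. Conversely, $I^n$ is the socle of $G$, and $W$ is the group of permutations which $G$ induces on its simple factors. So the conjugacy class of $W$ is determined even by the isomorphism class of $G$. Finally, the first assertion applies to any finite group containing $I\wr S_n$, and shows that its order is at most $60^nn!$. Hence $I\wr S_n$ is maximal.
\end{proof}

\subsection{Two consequences}

\begin{corollary}
There are exactly $2^n$ conjugacy classes of injective homomorphisms $A_5^n\to\Cr(n)$.
\end{corollary}

\begin{proof}
We have just seen that each class is represented by an action on $Z_n$ in which the $i$th factor acts only on the $i$th line. The group $A_5$ has two faithful actions on $\bbP^1$ up to isomorphism. By the uniqueness in Theorem \ref{main2}, a birational map which intertwines two such actions on $Z_n$ is biregular. It cannot permute the factors, so the $2^n$ classes are distinct.
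\end{proof}

Over any field $k$ of characteristic zero, $A_4$ acts on the conic
$$Q:\ x^2+y^2+z^2=0$$
by changes of signs and cyclic permutations of the coordinates.

\begin{corollary}
Let $X$ be a geometrically rationally connected variety of dimension $n$ over $k$, and let $G\subset\Bir_k(X)$ be a finite group involving $A_4^n$. Then there is a birational map $X\dashrightarrow Q^n$ over $k$ which makes $G$ biregular. In particular, the Cremona group of rank $n$ over $k$ has a finite subgroup involving $A_4^n$ if and only if $-1$ is a sum of two squares in $k$.
\end{corollary}

\begin{proof}
The group $G$ contains $A_4^n$ by Proposition \ref{quot}. Over $\bar k$ there is a unique $A_4^n$-equivariant birational map $X\dashrightarrow Q^n$. Being unique, it is defined over $k$. It makes $G$ biregular by Proposition \ref{regular}. The variety $Q^n$ is $k$-rational if and only if $Q$ has a $k$-point.
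\end{proof}

\section{What is left?}\label{left}

The following questions are not answered here.

\begin{itemize}
\item Is the Jordan constant of $\Cr(n)$ equal to $60^nn!$?
\end{itemize}
The group $A_5\wr S_n$ has no non-trivial normal abelian subgroup, so this number is a lower bound. Theorem \ref{main2} shows that a group giving a larger value cannot involve $A_4^n$.

\begin{itemize}
\item Classify the actions of a product of $m<n$ non-abelian simple groups when $m$ is close to $n$.
\end{itemize}
The examples suggest that most of the factors should be icosahedral and should split off projective lines. Our argument needs the equality in \eqref{rank}. Without it, sheaves supported in codimension 2 can contribute modulo $\frakm^2$, and the essential divisors depend on the model.

\begin{itemize}
\item Find the analog of Theorem \ref{main1} in characteristic $p>0$.
\end{itemize}
The list of groups is longer, since $L_2(p^a)^n$ acts on $(\bbP^1)^n$ for all $a$.

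\end{document}
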